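\documentclass{amsart}
\usepackage[body={6in, 8in}, a4paper]{geometry}
\usepackage{amssymb, amsmath, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\font\russ=wncyr10
\def\sha{\hbox{\russ\char88}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\inv}{inv}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ir}{\mathrm{Ir}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
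\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Uniform bounds in abelian towers]{Uniform bounds for Mordell--Weil and Selmer groups in abelian towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a number field $k$ of degree $d$, and let $k_\infty$ be any $\ZZ_p$-extension of $k$. We prove that all but finitely many characters of $\Gal(k_\infty/k)$ occur in $A(k_\infty)$ with multiplicity less than $8gd^2$. The growth numbers introduced by Mazur are therefore bounded in terms of $g$ and $d$ alone. No hypothesis is made on $A$, $k$ or $p$, and the same bound holds in every abelian $p$-adic Lie extension. Granted the finiteness of Tate--Shafarevich groups, we deduce a uniform bound for the Iwasawa coranks of Selmer groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field $k$ of degree $d$, and let $p$ be a prime. For an algebraic extension $F$ of $k$ we write $X(A/F)$ for the Pontryagin dual of the $p$-primary Selmer group of $A$ over $F$.

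If $F/k$ is finite and Galois, the most basic invariants of the Galois modules $A(F)$ and $X(A/F)$ are the multiplicities of the irreducible characters. Burns, Macias Castillo and Wuthrich \cite[\S2.4]{bmw} bound these multiplicities for $p$-extensions in terms of the Selmer rank over the base field. They assume conditions on the reduction of $A$ and on the norm maps between Tate--Shafarevich groups.

The classical case is that of the layers $k_n$ of a $\ZZ_p$-extension $k_\infty/k$. Mazur \cite{m72} conjectured that $A(k_\infty)$ is finitely generated when $k_\infty/k$ is cyclotomic. In other $\ZZ_p$-extensions the rank of $A(k_n)$ can grow like $c\,p^n$ with $c>0$. Mazur \cite{m83} called $c$ the `growth number'. He conjectured that it is at most $2$ when $A$ is an elliptic curve over $\QQ$ with good ordinary reduction at $p$ and $k$ is imaginary quadratic.

Precise answers are known for modular abelian varieties in certain towers, notably by work of Kato and Rohrlich \cite{kato, ro} and of Cornut and Vatsal \cite{co, va}. There are also bounds under conditions on the reduction at $p$, such as those of Im and Kim \cite{ik}. In general, descent shows that the rank of $A(k_n)$ is $O(p^n)$, but with a constant that depends on the arithmetic of $A$. To our knowledge it was not known whether growth numbers are bounded, even for elliptic curves over a single imaginary quadratic field.

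In this article we show that they are bounded in complete generality. For every $A$, $k$, $p$ and $k_\infty$ we prove that
\[ \rk A(k_n)\le 4gd(2d-1)\,p^n+O(1).\]
This is a special case of Theorem~\ref{main}, which bounds the multiplicities of all but finitely many characters of any abelian $p$-adic Lie extension of $k$. The constant does not involve the rank of $A(k)$, the conductor of $A$, the prime $p$ or the tower.

The proof has three parts. Firstly, Iwasawa theory shows that at almost every character $\chi$ the cup product with a suitable $\ZZ_p$-valued character of the tower vanishes. By global reciprocity, the points of the twist of $A$ by $\chi$ then lift to a semi-abelian variety in such a way that their $p$-adic logarithms satisfy many linear relations. Secondly, we descend the twist to a field over which its Weil restriction to $\QQ$ is isotypic. This ensures that algebraic subgroups cannot account for the relations. Thirdly, a transcendence estimate bounds the rank of a group of rational points that satisfies such relations.

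Several of the ingredients are well known. The first part is a form of the principle that universal norms are isotropic for $p$-adic heights \cite{mt}, applied to the height on the fine Selmer group studied by Perrin-Riou and Wuthrich (see \cite{wu}). The description of heights by extensions of $A$ by tori is due to Bloch \cite{bl}, and Bertrand \cite{be} applied transcendence methods to $p$-adic heights on CM elliptic curves. The estimate in the third part is that of Waldschmidt \cite{w81, w83}, who used it for tori to bound the Leopoldt defect.

Finally we stress that we do not prove either of Mazur's conjectures in general: where he predicts a growth number of at most $2$ we obtain $24$. By a separate and more elementary argument we do prove his finite generation conjecture, at all primes, for an explicit family of Jacobians of each dimension (Proposition~\ref{hyp}).

\section{Statements of the results}

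\subsection{Basic notations}
We fix an algebraic closure $\QQ^c$ of $\QQ$ and an embedding of it in an algebraic closure of $\QQ_p$. For a number field $K$ we set $G_K:=\Gal(\QQ^c/K)$, and we write $G_{K,S}$ for its largest quotient unramified outside a set of places $S$. For an abelian variety $B$ we write $B^t$ for the dual and $V_p(B)$ for the rational Tate module. We call $B$ `isotypic' if it is isogenous, over its base field, to a power of a simple abelian variety. The symbols $\Hom^0$ and $\End^0$ denote groups of homomorphisms tensored with $\QQ$.

For an abelian profinite group $\cG$ we write $\Ir(\cG)$ for its group of continuous $\QQ^c$-valued characters of finite order. A `flat of dimension $j$' in $\Ir(\cG)$ is a coset of a subgroup isomorphic to $(\QQ_p/\ZZ_p)^j$. Thus a flat of dimension zero is a single character.

\subsection{The setting}
Throughout, $A$ is any abelian variety of dimension $g\ge 1$ over a number field $k$ of degree $d$, and $p$ is any prime. We fix an abelian extension $\cK/k$ whose Galois group $\cG$ has an open subgroup isomorphic to $\ZZ_p^r$ for some $r$. For example, $\cK$ can be the ray class field of conductor $\mathfrak{f}p^\infty$ for any modulus $\mathfrak f$.

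For $\chi$ in $\Ir(\cG)$ we write $m_\chi$ for the multiplicity of $\chi$ in $\QQ^c\otimes A(\cK)$. For $1\le e\le d$ we set
\[ c_e:=\frac{4gd(2d-e)}{e}.\]

\subsection{The Galois structure of $A(\cK)$}

\begin{theorem}\label{main}
One has $m_\chi\le 4gd(2d-1)$ for all but finitely many $\chi$ in $\Ir(\cG)$.

More generally, for $1\le e\le d$ the characters $\chi$ with $m_\chi>c_e$ lie in a finite union of flats of dimension less than $e$.
\end{theorem}

The finite set of exceptions depends on $A$ and $\cK$. In particular, the theorem gives no bound for the rank of $A(k)$.

\begin{remark}\label{subfield}
Suppose that $\cK$ lies in the compositum of $k$ with an abelian extension of a subfield $k_1$ of degree $d_1$. Then the proof gives the bound $4gd(2d_1-1)$ in the first assertion. For $\cK=k(\mu_{p^\infty})$ this is $4gd$. In general no bound smaller than $gd/2$ is possible (see \S\ref{lower}).
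\end{remark}

\subsection{Some consequences for ranks}
In the next two results $k_\infty/k$ is a Galois extension with group $\ZZ_p^e$, where $e\ge1$. Class field theory shows that $e\le d$. We write $k_n$ for the subextension with group $(\ZZ/p^n)^e$.

\begin{corollary}\label{ranks}
One has $\rk A(k_n)\le c_e\,p^{en}+O(p^{(e-1)n})$. In particular, the following claims are valid.
\begin{enumerate}
\item[(i)] If $A$ is an elliptic curve, $k$ is quadratic and $e=1$, then $\rk A(k_n)\le 24\,p^n+O(1)$.
\item[(ii)] If $k$ is totally imaginary and $k_\infty$ is the compositum of all its $\ZZ_p$-extensions, then $\rk A(k_n)\le 12\,g\,[k_n:\QQ]$ for all large $n$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{selmer}
Assume that $\sha(A/k_n)[p^\infty]$ is finite for every $n$. Then the rank of $X(A/k_\infty)$ over $\ZZ_p[[\Gal(k_\infty/k)]]$ is at most $c_e+gd$, and hence less than $8gd^2/e$.
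\end{corollary}

\begin{remark}
A proof of the finiteness of Tate--Shafarevich groups has recently been announced by OpenAI (see the introduction of \cite{ge}). We keep finiteness as an explicit hypothesis in Corollary~\ref{selmer} and use it nowhere else.
\end{remark}

\section{Proofs}

We give the transcendence estimate in \S\ref{general} and use it in \S\ref{finite level} to bound the rank of a single abelian variety. Theorem~\ref{main} is proved in \S\ref{proof main} and its corollaries in \S\ref{proof cors}.

\subsection{General observations}\label{general}
Let $\bG$ be a semi-abelian variety over $\QQ$ of dimension $N\ge1$ and let $U$ be a finitely generated subgroup of $\bG(\QQ)$. We set
\[ \mu(U,\bG):=\min_{\bG'}\frac{\rk\bigl(U/(U\cap \bG')\bigr)}{\dim(\bG/\bG')},\]
where $\bG'$ runs over the connected proper algebraic subgroups of $\bG$ over $\QQ^c$. This number is unchanged if $U$ is replaced by a subgroup of finite index.

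Fix an embedding of $\bG$ in a projective space over $\QQ$ as in \cite{se}, and fix generators $u_1,\dots,u_R$ of $U$. Let $U(Y)$ be the set of sums $\sum y_iu_i$ with integers $0\le y_i\le Y$. We use the following two facts, in which $C_1$ and $C_2$ are positive constants independent of $Y\ge1$.
\begin{itemize}
\item[(H)] The points of $U(Y)$ have logarithmic height at most $C_1Y^2$ (Serre \cite{se}).
\item[(Z)] A homogeneous polynomial that vanishes on $U(Y)$ but not on $\bG$ has degree greater than $C_2Y^{\mu(U,\bG)}$ (Masser and W\"ustholz \cite[Main Theorem]{mw}; see also \cite[Th\'eor\`eme 2.1]{ph}).
\end{itemize}

The next result is a $p$-adic form of Waldschmidt's theorem \cite{w81, w83}. We include a proof, which uses Laurent's method of interpolation determinants.

\begin{proposition}\label{trans}
Assume that $U$ is relatively compact in $\bG(\QQ_p)$. Let $n$ be the dimension of the $\QQ_p$-span of $\log U$ in $\QQ_p\otimes\Lie\bG$. If $n<N$, then $\mu(U,\bG)\le 2n/(N-n)$.
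\end{proposition}

\begin{proof}
Set $\mu:=\mu(U,\bG)$. We may assume that $\mu>0$, so that $U$ is infinite and $n\ge1$. Choose homogeneous coordinates $X_i$ such that the origin is $(1:0:\dots:0)$ and $X_1/X_0,\dots,X_N/X_0$ are algebraically independent on $\bG$.

Let $z=(z_1,\dots,z_n)$ be linear coordinates on the span of $\log U$. Near zero each function $(X_i/X_0)\circ\exp$ is a convergent power series in $z$ without constant term. After rescaling $z$ we may assume that these series lie in $\ZZ_p[[z]]$. After passing to a subgroup of finite index we may assume that every point of $U$ is $\exp(z)$ for some $z$ in $(p\ZZ_p)^n$. We give each point of $U$ coprime integer coordinates. Its coordinate $X_0$ is then a $p$-adic unit.

Let $Y$ be large and set $D:=\lfloor C_2Y^\mu\rfloor$ and $M:=\binom{D+N}{N}$. Let $P_1,\dots,P_M$ be the monomials of degree $D$ in $X_0,\dots,X_N$. By (Z) they are linearly independent on $U(Y)$. Hence there are points $x_1,\dots,x_M$ of $U(Y)$ for which the integer $\Delta:=\det(P_i(x_j))$ is non-zero. By (H) one has
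\[ \log|\Delta|\le M\log M+C_1MDY^2.\]

Up to a $p$-adic unit, $\Delta$ is equal to $\det(f_i(z^{(j)}))$ with $f_i\in\ZZ_p[[z]]$ and $z^{(j)}\in(p\ZZ_p)^n$. Expand each $f_i$ in monomials $z^\alpha$. Only terms with $M$ distinct exponents $\alpha_1,\dots,\alpha_M$ contribute to the determinant, and such a term is divisible by $p^{|\alpha_1|+\dots+|\alpha_M|}$. At most $M/2$ exponents have $|\alpha|<\lfloor (M/2)^{1/n}\rfloor$. It follows that
\[ \log|\Delta|\ge (M/2)\lfloor (M/2)^{1/n}\rfloor\log p.\]
The two estimates give $D^{N/n}=O(DY^2)$. Letting $Y$ tend to infinity we obtain $\mu(N/n-1)\le2$.
\end{proof}

\subsection{A bound at finite level}\label{finite level}

\begin{proposition}\label{key}
Let $K$ be a number field of degree $\delta$ and $B$ a simple abelian variety over $K$ of dimension $b$. Let $S$ be a finite set of places containing the archimedean places, the $p$-adic places and the places of bad reduction. Assume the following conditions.
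\begin{enumerate}
\item[(a)] The Weil restriction $\bB:=\Res_{K/\QQ}B$ is isotypic.
\item[(b)] There is a subspace $\cL$ of $H^1(G_{K,S},\QQ_p)$ of dimension $e\ge1$ such that the cup product $\cL\times H^1(G_{K,S},V_p(B^t))\to H^2(G_{K,S},V_p(B^t))$ is zero.
\end{enumerate}
Then $\rk B(K)\le 4\delta b(2\delta-e)/e$.
\end{proposition}

Before starting the proof we fix some notation. Let $G$ be a semi-abelian variety over $K$. We write $\kappa$ for the Kummer map from $\QQ_p\otimes G(K)$ to the cohomology of $V_p(G)$. For $v\mid p$, the local Kummer map on a compact open subgroup of $G(K_v)$ induces a $\QQ_p$-linear map
\[ \kappa_v:K_v\otimes_K\Lie G\to H^1(K_v,V_p(G)).\]
This map is functorial in $G$. If $u$ lies in a compact subgroup of $G(K_v)$, then its Kummer class is $\kappa_v(\log u)$.

Taking $G=\Gm$, we attach to each $\lambda$ in $H^1(G_{K,S},\QQ_p)$ the linear form
\[ \lambda_p:\QQ_p\otimes K\to\QQ_p,\qquad (t_v)_{v\mid p}\mapsto\sum_{v\mid p}\inv_v\bigl(\kappa_v(t_v)\cup\lambda\bigr).\]
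If $\lambda_p=0$, then local class field theory shows that $\lambda$ is everywhere unramified, and so $\lambda=0$. Thus $\lambda\mapsto\lambda_p$ is injective. In particular $e\le\delta$.

Set $R:=\rk B(K)=\rk B^t(K)$. The proposition is clear if $R<b$. We may therefore choose $\ZZ$-independent points $Q_1,\dots,Q_b$ in $B^t(K)$. They define an extension
\[ 0\to\Gm^b\to G\to B\to0\]
over $K$. Its Weil restriction $\bG$ is an extension of $\bB$ by the torus $\bT:=\Res_{K/\QQ}\Gm^b$, and has dimension $N=2\delta b$.

\begin{lemma}\label{lift}
There is a subgroup $U$ of $G(K)$ which maps isomorphically onto a subgroup of finite index in $B(K)$ and is relatively compact in $G(K_v)$ for every finite place $v$.
\end{lemma}

\begin{proof}
It is enough to show that each point of $B(K)$ has a positive multiple with a lift that lies in a compact subgroup of every $G(K_v)$. One then applies this to $R$ independent points.

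By Hilbert's Theorem 90 the given point has a lift $u$ in $G(K)$. For $v$ outside a finite set $S'$ this lift is an integral point of a smooth model of $G$. For $v$ in $S'$ choose a compact open subgroup $W_v$ of $G(K_v)$. Its image in the compact group $B(K_v)$ is open, and so has finite index. Hence there is an integer $n\ge1$ such that $nu\in t_v+W_v$ with $t_v\in\Gm^b(K_v)$, for all $v$ in $S'$.

Let $h$ be the class number of $K$. There is a point $t$ of $\Gm^b(K)$ whose coordinates have the same valuations as those of $ht_v$ for $v$ in $S'$ and are units elsewhere. Then $hnu-t$ is a lift of the required kind.
\end{proof}

We fix such a group $U$ and regard it as a subgroup of $\bG(\QQ)$.

\begin{lemma}\label{relations}
The $\QQ_p$-span of $\log U$ has codimension at least $eb$ in $\QQ_p\otimes\Lie\bG$.
\end{lemma}

\begin{proof}
Let $c$ be an element of $\QQ_p\otimes U$ whose logarithm lies in $\QQ_p\otimes\Lie\bT=(\QQ_p\otimes K)^b$. Write $\log c=(t^{(1)},\dots,t^{(b)})$. We claim that
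\begin{equation}\label{rel}
\lambda_p(t^{(i)})=0\qquad\text{for all $\lambda\in\cL$ and $1\le i\le b$.}
\end{equation}
These are $eb$ independent conditions. The span of $\log U$ then meets $\QQ_p\otimes\Lie\bT$ in a subspace of codimension at least $eb$, and the lemma follows.

To prove \eqref{rel}, let $G_i$ be the quotient of $G$ that is the extension of $B$ by $\Gm$ defined by $Q_i$. Set $W:=V_p(G_i)$. The Cartier dual of $G_i$ is the $1$-motive $[\ZZ\to B^t]$ that sends $1$ to $Q_i$ (see \cite[\S10.2]{de}). Hence the exact sequence
\[ 0\to V_p(B^t)\to W^*(1)\to\QQ_p\to0\]
has class $\pm\kappa(Q_i)$. The associated connecting map sends $\lambda$ to $\pm\lambda\cup\kappa(Q_i)$, which is zero by (b). So $\lambda$ lifts to a class $\tilde\lambda$ in $H^1(G_{K,S},W^*(1))$.

Let $x$ be the Kummer class, with values in $W$, of the image of $c$. It is unramified outside a finite set of places, and global reciprocity gives
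\[ \sum_v\inv_v(x\cup\tilde\lambda)=0.\]
The archimedean terms vanish since the coefficients are $\QQ_p$-vector spaces. If $v$ lies above a prime $\ell\ne p$, then a subgroup of finite index in $U$ lies in a pro-$\ell$ subgroup of $G(K_v)$, and so $x$ is trivial at $v$. If $v\mid p$, then the localisation of $x$ is the image of $\kappa_v(t_v^{(i)})$ under the map induced by $\QQ_p(1)\to W$. The term at $v$ is therefore $\inv_v(\kappa_v(t_v^{(i)})\cup\lambda)$. The sum is thus equal to $\lambda_p(t^{(i)})$, which proves \eqref{rel}.
\end{proof}

\begin{lemma}\label{subgroups}
One has $\mu(U,\bG)\ge R/(2\delta b)$.
\end{lemma}

\begin{proof}
Let $\bG'$ be a connected algebraic subgroup of $\bG$ over $\QQ^c$. Let $\bB'$ be its image in $\bB$ and set $s:=\dim(\bB/\bB')$. It suffices to prove that
\begin{equation}\label{two}
\rk\bigl(U/(U\cap\bG')\bigr)\ge \frac{Rs}{\delta b}\qquad\text{and}\qquad\dim(\bG/\bG')\le2s.
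\end{equation}

Let $\bB''$ be the identity component of the Zariski closure of $\bB(\QQ)\cap\bB'$. It is an abelian subvariety of $\bB$ that is defined over $\QQ$ and contained in $\bB'$. By (a), the ratio of rank to dimension is $R/(\delta b)$ for every non-zero abelian subvariety over $\QQ$. Hence $\bB(\QQ)\cap\bB'$ has rank at most $R\dim(\bB')/(\delta b)$. The image of $U$ in $\bB/\bB'$ therefore has rank at least $Rs/(\delta b)$. This gives the first inequality.

For the second we must show that $\dim\bT/(\bT\cap\bG')\le s$. Let $\tau_1,\dots,\tau_\delta$ be the embeddings of $K$ in $\QQ^c$. Over $\QQ^c$ one has $\bB^t=\prod_j\tau_jB^t$, and the character group of $\bT$ is $\bigoplus_j\ZZ^b$. The push-out of $\bG$ along a character $x=(x_{j,i})$ is the extension of $\bB$ by $\Gm$ defined by the point
\[ Q(x):=\Bigl(\sum_i x_{j,i}\,\tau_jQ_i\Bigr)_j\in\bB^t(\QQ^c).\]
Let $X'$ be the group of characters that are trivial on $\bT\cap\bG'$. For $x$ in $X'$ the image of $\bG'$ splits this push-out over $\bB'$. Hence $Q(x)$ lies in the kernel $C$ of $\bB^t\to(\bB')^t$, which has dimension $s$.

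Let $X'_j$ and $C_j$ be the subgroups of $X'$ and $C$ on which the first $j-1$ components vanish. Suppose that $X'_j\ne X'_{j+1}$. Then the projection of $C_j$ to $\tau_jB^t$ contains the image under $\tau_j$ of a non-torsion point of $B^t(K)$. Since $B^t$ is simple over $K$, such a point generates a Zariski dense subgroup. The projection is therefore surjective, and $\dim C_j-\dim C_{j+1}=b$.

This can happen for at most $s/b$ values of $j$. Each quotient $X'_j/X'_{j+1}$ has rank at most $b$. Hence $\dim\bT/(\bT\cap\bG')=\rk X'\le s$, and \eqref{two} is proved.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
By Lemma~\ref{relations} we may apply Proposition~\ref{trans} with $N=2\delta b$ and $n\le(2\delta-e)b$. Together with Lemma~\ref{subgroups} this gives
\[ \frac{R}{2\delta b}\le\mu(U,\bG)\le\frac{2(2\delta-e)}{e}.\qedhere\]
\end{proof}

\subsection{The proof of Theorem \ref{main}}\label{proof main}
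The first assertion is the case $e=1$ of the second. We fix $e$ and call a set of characters `small' if it lies in a finite union of flats of dimension less than $e$. We assume that the set of $\chi$ with $m_\chi>c_e$ is not small and derive a contradiction.

Set $\mathbf A:=\Res_{k/\QQ}A$. Choose a totally imaginary finite Galois extension $L$ of $\QQ$ containing $k$ such that all geometric endomorphisms of $\mathbf A$ are defined over $L$ and the group $\Gamma:=\Gal(\cK L/L)$ is isomorphic to $\ZZ_p^r$. Let $S$ be a finite set of places of $\QQ$ containing $p$, $\infty$, the primes that ramify in $L$ and the primes of bad reduction for $\mathbf A$. We use the same letter for the set of places above $S$ in any number field.

Write $\Lambda:=\ZZ_p[[\Gamma]]$, with its tautological action of $G_{L,S}$, and let $T$ be the $p$-adic Tate module of $\mathbf A$. The group $G_{L,S}$ has $p$-cohomological dimension at most two, and its cohomology with finite $p$-primary coefficients is finite \cite[\S8.3]{nsw}. Hence
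\[ \mathcal H:=H^2(G_{L,S},T\otimes_{\ZZ_p}\Lambda)\]
is a finitely generated $\Lambda$-module. Since $H^2$ is right exact, for every finite $\Lambda$-algebra $\Omega$ one has
\begin{equation}\label{base change}
H^2(G_{L,S},T\otimes_{\ZZ_p}\Omega)\cong\mathcal H\otimes_\Lambda\Omega.
\end{equation}
We fix a presentation matrix $\Phi$ for $\mathcal H$.

\subsubsection{The choice of a character}
We use a theorem of Monsky \cite[Theorem 2.6]{mo}: the set of characters in $\Ir(\Gamma)$ at which a given element of $\Lambda$ vanishes is a finite union of flats. We also note that every subgroup of $\Ir(\Gamma)$ is a finite union of flats, since its maximal divisible subgroup has finite index. Hence the intersection of two flats is a finite union of flats.

For a character $\psi$ of $G_L$ and $\tau$ in $G_\QQ$ we set $\psi^\tau(\gamma):=\psi(\tau^{-1}\gamma\tau)$. Let $\Sigma\subseteq\Ir(\Gamma)$ be the set of restrictions of the characters $\chi$ with $m_\chi>c_e$. Restriction has finite kernel, so $\Sigma$ is not small. The stabiliser in $G_\QQ$ of an element of $\Sigma$ contains $G_k$, so only finitely many stabilisers occur. After shrinking $\Sigma$, whilst keeping it not small, we may assume that all its elements have the same stabiliser $G_K$. Here $K$ is a subfield of $k$.

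Choose a flat $Z$ of least dimension such that $\Sigma\cap Z$ is not small. Then $\dim Z\ge e$. A flat that is properly contained in $Z$ has smaller dimension, so no finite union of such flats covers $\Sigma\cap Z$. This has two consequences.

Firstly, the subgroup of $G_K$-invariant characters in $\Ir(\Gamma)$ contains $\Sigma\cap Z$, and so it contains $Z$. Secondly, by Monsky's theorem we can choose $\psi$ in $\Sigma\cap Z$ such that
\begin{equation}\label{generic}
\text{every minor of $\Phi$ that vanishes at $\psi$ vanishes on all of $Z$.}
\end{equation}
We fix a character $\chi$ in $\Ir(\cG)$ which restricts to $\psi$ and has $m_\chi>c_e$.

Write $Z=\psi\cdot\Ir(\Gamma')$, where $\Gamma'$ is a quotient of $\Gamma$ isomorphic to $\ZZ_p^{\dim Z}$. All characters in $\Ir(\Gamma')$ are $G_K$-invariant. Hence so are all continuous homomorphisms $\Gamma'\to\ZZ_p$, and we obtain a subspace
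\[ \Hom(\Gamma',\QQ_p)\subseteq H^1(G_{L,S},\QQ_p)^{\Gal(L/K)}=H^1(G_{K,S},\QQ_p).\]
We let $\cL$ be any subspace of $\Hom(\Gamma',\QQ_p)$ of dimension $e$.

\subsubsection{The twist}
Let $E:=\QQ(\chi)$ be the field of values of $\chi$. Let $A_\chi$ be the twist of $A$ by the $G_k$-lattice $\ZZ[\chi]$, as in \cite{mrs}. This is an abelian variety over $k$ with an action of $\ZZ[\chi]$. One has $A_\chi(\QQ^c)=A(\QQ^c)\otimes\ZZ[\chi]$, with $\gamma\in G_k$ acting as $\gamma\otimes\chi(\gamma)$.

We set $B_\chi:=\Res_{k/K}A_\chi$. Galois conjugate characters have equal multiplicities, and so
\begin{equation}\label{dim rank}
\dim B_\chi=g\,[E:\QQ]\,[k:K],\qquad \rk B_\chi(K)=m_\chi\,[E:\QQ].
\end{equation}
Over $L$ the variety $B_\chi$ is the product of the conjugates $\sigma A_\chi$ for $\sigma$ in $G_K/G_k$. Since $\psi$ is $G_K$-invariant, for every $\tau$ in $G_\QQ$ there is an $E$-linear identification over $L$
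\begin{equation}\label{over L}
\tau B_\chi=\prod_{\sigma\in G_K/G_k}(\tau\sigma A)\otimes\ZZ[\chi],\qquad\text{with $G_L$ acting on $\ZZ[\chi]$ by $\psi^\tau$.}
\end{equation}

The next two lemmas verify the hypotheses of Proposition~\ref{key} for each simple isogeny factor $B$ of $B_\chi$ over $K$.

\begin{lemma}
The variety $\Res_{K/\QQ}B$ is isotypic.
\end{lemma}

\begin{proof}
The isogeny category of abelian varieties over $K$ with an action of $E$ is semisimple. Hence $B$ is an isogeny factor of a summand $C$ of $B_\chi$ for which $\End^0_E(C)$ is a division algebra. By adjunction,
\[ \End^0_E(\Res_{K/\QQ}C)\cong\Bigl(\bigoplus_{\tau\in G_\QQ/G_K}\Hom^0_{E,\QQ^c}(\tau C,C)\Bigr)^{G_K}.\]
The summand indexed by $\tau$ embeds $G_L$-equivariantly in $\Hom^0_{E,\QQ^c}(\tau B_\chi,B_\chi)$. By \eqref{over L} and the choice of $L$, the group $G_L$ acts on this $E$-vector space through the scalar character $\psi/\psi^\tau$. If $\tau\notin G_K$ this character is non-trivial, and the summand has no non-zero $G_L$-invariants.

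The natural injection $\End^0_E(C)\to\End^0_E(\Res_{K/\QQ}C)$ is therefore bijective, and its target is a division algebra. The idempotents that define the isotypic components of $\Res_{K/\QQ}C$ are central, so they lie in this algebra. Thus $\Res_{K/\QQ}C$ is isotypic, and so is its factor $\Res_{K/\QQ}B$.
\end{proof}

\begin{lemma}
Cup product with any element of $\cL$ annihilates $H^1(G_{K,S},V_p(B^t))$.
\end{lemma}

\begin{proof}
Restriction from $K$ to $L$ is injective on cohomology with coefficients in a $\QQ_p$-vector space. Let $\mathcal O:=\ZZ_p[\psi]$, with $G_L$ acting by $\psi$. By \eqref{over L}, the $G_{L,S}$-module $V_p(B^t)\cong V_p(B)$ is a direct summand of a sum of copies of $V:=\QQ_p\otimes_{\ZZ_p}T\otimes_{\ZZ_p}\mathcal O$. It therefore suffices to show that each non-zero $\lambda:\Gamma'\to\ZZ_p$ annihilates $H^1(G_{L,S},V)$.

Make $\Omega:=\mathcal O[[t]]$ into a finite $\Lambda$-algebra by $\gamma\mapsto\psi(\gamma)(1+t)^{\lambda(\gamma)}$, and set $M:=T\otimes_{\ZZ_p}\Omega$. By \eqref{base change} the image $\Phi(t)$ of $\Phi$ is a presentation matrix for $H^2(G_{L,S},M)$. By \eqref{generic}, a minor of $\Phi(t)$ that vanishes at $t=0$ also vanishes at $t=\zeta-1$ for all $\zeta$ in $\mu_{p^\infty}$. It is therefore zero by the Weierstrass preparation theorem.

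Thus $\Phi(t)$ and $\Phi(0)$ have the same rank. The localisation of $H^2(G_{L,S},M)$ at the prime ideal $(t)$ is then free, and so $H^2(G_{L,S},M)[t]$ is a torsion $\mathcal O$-module. The exact sequence
\[ H^1(G_{L,S},M)\to H^1(G_{L,S},M/tM)\to H^2(G_{L,S},M)[t]\]
now shows that every class in $H^1(G_{L,S},V)$ lifts to $H^1(G_{L,S},\QQ_p\otimes M/t^2M)$. So the connecting map of
\[ 0\to V\xrightarrow{\ t\ }\QQ_p\otimes M/t^2M\to V\to0\]
vanishes on $H^1(G_{L,S},V)$. Up to sign this map is cup product with $\lambda$.
\end{proof}

\subsubsection{Completion of the proof}
Set $\delta:=[K:\QQ]$. We apply Proposition~\ref{key} to each simple factor of $B_\chi$ and add the resulting inequalities. By \eqref{dim rank} this gives
\[ m_\chi\le\frac{4\delta(2\delta-e)}{e}\,g\,[k:K]=\frac{4gd(2\delta-e)}{e}\le c_e.\]
This contradicts the choice of $\chi$, and Theorem~\ref{main} follows.

In the situation of Remark~\ref{subfield} the character $\psi$ is the restriction of a character of $G_{k_1}$. Hence $K\subseteq k_1$ and $\delta\le d_1$, which gives the bound stated there.

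\subsection{The proofs of Corollaries \ref{ranks} and \ref{selmer}}\label{proof cors}

\subsubsection{The proof of Corollary \ref{ranks}}
We apply Theorem~\ref{main} with $\cK=k_\infty$. The rank of $A(k_n)$ is the sum of $m_\chi$ over the $p^{en}$ characters of order dividing $p^n$. A flat of dimension $j$ contains at most $p^{jn}$ of these. So all but $O(p^{(e-1)n})$ of the terms are at most $c_e$. The remaining terms are bounded, by the first assertion of the theorem. This proves the main estimate, and claim (i) is a special case.

In claim (ii) class field theory gives $e\ge d/2+1$. Hence $c_e<12gd$, and the claim follows.

\subsubsection{The proof of Corollary \ref{selmer}}
Let $S$ consist of the archimedean places, the $p$-adic places and the places of bad reduction. Set $H_n:=H^1(G_{k_n,S},A[p^\infty])$ for $n\le\infty$, and $\Gamma_n:=\Gal(k_\infty/k_n)$. Let $h$ be the rank over $\ZZ_p[[\Gamma_0]]$ of the Pontryagin dual of $H_\infty$. This dual is finitely generated and has $X(A/k_\infty)$ as a quotient, so it suffices to bound $h$.

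Specialising a presentation matrix at a character cannot increase its rank. Hence $H_\infty^{\Gamma_n}$ has $\ZZ_p$-corank at least $hp^{en}$. The cokernel of $H_n\to H_\infty^{\Gamma_n}$ embeds in $H^2(\Gamma_n,A(k_\infty)[p^\infty])$, which has corank at most $2g\binom e2$. Thus $hp^{en}\le\cork H_n+O(1)$.

The Selmer group over $k_n$ is the kernel of the map $H_n\to\bigoplus_{v\in S}H^1(k_{n,v},A)[p^\infty]$. By local duality the target has corank $g[k_n:\QQ]$. By hypothesis the kernel has corank $\rk A(k_n)$. We deduce that
\[ hp^{en}\le\rk A(k_n)+gd\,p^{en}+O(1),\]
and Corollary~\ref{ranks} gives $h\le c_e+gd=gd(8d-3e)/e$.

\section{Examples}

\subsection{A lower bound}\label{lower}
Let $A_0$ be an elliptic curve over $\QQ$ and $K$ an imaginary quadratic field in which all primes of bad reduction split. Let $p>3$ be a prime of good ordinary reduction that divides neither the discriminant nor the class number of $K$. Let $K_\infty$ be the anticyclotomic $\ZZ_p$-extension. By the results of Cornut and Vatsal on Heegner points \cite{co, va}, almost every character of $\Gal(K_\infty/K)$ occurs in $A_0(K_\infty)$.

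Choose distinct primes $q_1,\dots,q_s\ne p$ of good reduction that are congruent to $1$ modulo $4$ and split in $K$. The same statement holds for the twist of $A_0$ by any product of the $q_i$. Take $k:=K(\sqrt{q_1},\dots,\sqrt{q_s})$, $\cK:=kK_\infty$ and $A:=A_0^g$. Then $m_\chi\ge2^sg=gd/2$ for almost all $\chi$. So the dependence on $g$ in Theorem~\ref{main} is best possible, and the best dependence on $d$ lies between $d$ and $d^2$.

\subsection{Jacobians with growth number zero}
To end the article we give abelian varieties of every dimension for which the full conclusion of the theorem of Kato and Rohrlich holds. The argument adapts Greenberg's use of parity conditions in descent \cite[\S5]{gr}. Descent at a prime different from that of the tower was used for CM elliptic curves by Lamplugh \cite{la}, and related $2$-descents on hyperelliptic Jacobians appear in \cite{dlw}.

Let $g\ge2$ and let $M\ge4g$ be a power of $2$. We partition $\{1,\dots,2g+2\}$ into the pairs
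\[ I_0=\{1,3\},\qquad I_j=\{2j,2j+3\}\quad(1\le j<g),\qquad I_g=\{2g,2g+2\}.\]

\begin{proposition}\label{hyp}
Let $a_1<\dots<a_{2g+2}$ be integers such that $a_i\equiv j\pmod M$ for $i\in I_j$. Set $f(x):=\prod_i(x-a_i)$ and let $J$ be the Jacobian of $y^2=f(x)$. Then $J(\QQ(\mu_{N^\infty}))$ is finitely generated for every natural number $N$.
\end{proposition}

The generic hyperelliptic Jacobian has endomorphism ring $\ZZ$. By \cite{ma} the same is true of $J$ for almost all such choices of the $a_i$, and then $J$ is neither of $\mathrm{GL}_2$-type nor of CM type.

\begin{proof}
We may assume that $4\mid N$. Let $F$ be the maximal real subfield of $\QQ(\mu_{N^n})$. For $\epsilon=\pm1$ let $J_\epsilon$ be the Jacobian of $y^2=\epsilon f(x)$. The rank of $J(\QQ(\mu_{N^n}))$ is the sum of the ranks of the two groups $J_\epsilon(F)$. We shall bound the order of $J_\epsilon(F)/2J_\epsilon(F)$ independently of $n$.

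This suffices. Indeed, the torsion subgroup of $J(\QQ(\mu_{N^\infty}))$ has finite order $t$ by Ribet's theorem \cite{ri}. If the rank is constant from level $n$ onwards, then $tJ(\QQ(\mu_{N^\infty}))\subseteq J(\QQ(\mu_{N^n}))$.

Let $s$ be the number of primes of $F$ that divide $2\prod_{i<j}(a_i-a_j)$, and let $\rho$ be the $2$-rank of the narrow class group of $F$. Every prime is finitely decomposed in $\QQ(\mu_{N^\infty})$, so $s$ is bounded. We claim that $\rho$ is also bounded.

Friedman \cite{fr} proved that, for all sufficiently large layers of $\QQ(\mu_{N^\infty})/\QQ(\mu_N)$, the order of the $2$-class group depends only on the $2$-part of the degree. Since $2$-class groups inject in extensions of odd degree, the $2$-class group of $\QQ(\mu_{N^n})$ is, for large $n$, that of a layer of the cyclotomic $\ZZ_2$-extension of a fixed abelian field. Its rank is therefore bounded, by the theorem of Ferrero and Washington \cite{fw}. Since $\QQ(\mu_{N^n})=F(\sqrt{-1})$, the number $\rho$ exceeds this rank by at most one.

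Two subgroups of $F^\times/F^{\times2}$ have order $2^\rho$. The first is the group $V_1$ of classes whose square roots generate extensions unramified at all finite places. The second is the group $V_2$ of totally positive classes with even valuation everywhere. To see the latter, let $O^+$ be the group of totally positive units modulo squares. Taking generators of squares of ideals maps the $2$-torsion of the narrow class group onto $V_2/O^+$. The kernel consists of the narrow classes of principal ideals, and has order $|O^+|$ because $F$ is totally real.

For a pair $I=\{i,j\}$ set $q_I(x):=(x-a_i)(x-a_j)$. Evaluating $q_I$ on divisors of degree zero that avoid its zeros and poles gives a homomorphism $\partial_I:J_\epsilon(F)\to F^\times/F^{\times2}$. It is the Kummer map followed by the Weil pairing with the $2$-torsion point attached to $I$ (see \cite{sc}). Its values have even valuation away from the $s$ primes above. If a set of pairs forms a connected graph on $\{1,\dots,2g+2\}$, then the corresponding points generate $J_\epsilon[2]$, and the maps $\partial_I$ are jointly injective on $J_\epsilon(F)/2J_\epsilon(F)$.

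We use the pairs $I_0,\dots,I_g$ together with the pairs $\{2j-1,2j\}$ for $1\le j\le g+1$ if $\epsilon=1$, or the pairs $\{2j,2j+1\}$ for $1\le j\le g$ if $\epsilon=-1$. In both cases the graph is connected. It remains to show that each of these $\partial_I$ has image of order at most $2^{s+\rho}$. We represent points by divisors that avoid the Weierstrass points and the points at infinity.

If $I$ is one of the consecutive pairs, then $\epsilon f$ is negative between the two roots of $q_I$. So $q_I$ is positive at the real points of such a divisor, and the values of $\partial_I$ are totally positive. A subgroup of index at most $2^s$ in the image therefore lies in $V_2$.

Now let $I$ be one of the $I_j$. Let $w$ be a $2$-adic place of $F$ and $F_w^{\rm un}$ the maximal unramified extension of $F_w$. Consider a point $(x,y)$ with $y\ne0$ over a finite extension $F'$ of $F_w^{\rm un}$. Choose a root $a_i$ nearest to $x$, with $i\in I_h$ say. If $a$ and $a'$ are the roots attached to any $I_j$ with $j\ne h$, then the congruences modulo $M$ give
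\[ |a-a'|\le|4|\,|a-a_i|\le|4|\,|x-a|.\]
Hence $(x-a')/(x-a)\equiv1\pmod 4$. This element is a square in $F'$, since the residue field is algebraically closed. So $q_{I_j}(x)$ is a square for $j\ne h$, and the equation of the curve shows that $\epsilon q_{I_h}(x)$ is a square too.

Taking norms, we find that every value of $\partial_I$ is $\pm1$ times a square in $F_w^{\rm un}$. A subgroup of index at most $2^s$ in the image therefore lies in $V_1$, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{be} D. Bertrand, \emph{Valeurs de fonctions th\^eta et hauteurs $p$-adiques}, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Progr. Math. 22, Birkh\"auser, 1982, 1--11.

\bibitem{bl} S. Bloch, \emph{A note on height pairings, Tamagawa numbers, and the Birch and Swinnerton-Dyer conjecture}, Invent. Math. 58 (1980), 65--76.

\bibitem{bmw} D. Burns, D. Macias Castillo and C. Wuthrich, \emph{On the Galois structure of Selmer groups}, Int. Math. Res. Not. (2015), 11909--11933.

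\bibitem{co} C. Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. 148 (2002), 495--523.

\bibitem{dlw} H. B. Daniels, \'A. Lozano-Robledo and E. Wallace, \emph{Bounds of the rank of the Mordell--Weil group of Jacobians of hyperelliptic curves}, arXiv:1708.07896.

\bibitem{de} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974), 5--77.

\bibitem{fw} B. Ferrero and L. Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. 109 (1979), 377--395.

\bibitem{fr} E. Friedman, \emph{Ideal class groups in basic $\ZZ_{p_1}\times\dots\times\ZZ_{p_s}$-extensions of abelian number fields}, Invent. Math. 65 (1982), 425--440.

\bibitem{ge} T. Gehrunger, \emph{The Parity Conjecture for semistable genus-$2$ Jacobians}, arXiv:2612.48326.

\bibitem{gr} R. Greenberg, \emph{Iwasawa theory for elliptic curves}, Lecture Notes in Math. 1716, Springer, 1999, 51--144.

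\bibitem{ik} B.-H. Im and B. D. Kim, \emph{Ranks of rational points of the Jacobian varieties of hyperelliptic curves}, arXiv:1702.07837.

\bibitem{kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004), 117--290.

\bibitem{la} J. Lamplugh, \emph{An analogue of the Washington--Sinnott theorem for elliptic curves with complex multiplication I}, J. Lond. Math. Soc. 91 (2015), 609--642.

\bibitem{ma} D. Masser, \emph{Specializations of endomorphism rings of abelian varieties}, Bull. Soc. Math. France 124 (1996), 457--476.

\bibitem{mw} D. Masser and G. W\"ustholz, \emph{Zero estimates on group varieties I}, Invent. Math. 64 (1981), 489--516.

\bibitem{m72} B. Mazur, \emph{Rational points of abelian varieties with values in towers of number fields}, Invent. Math. 18 (1972), 183--266.

\bibitem{m83} B. Mazur, \emph{Modular curves and arithmetic}, Proceedings of the International Congress of Mathematicians (Warsaw, 1983), PWN, 1984, 185--211.

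\bibitem{mrs} B. Mazur, K. Rubin and A. Silverberg, \emph{Twisting commutative algebraic groups}, J. Algebra 314 (2007), 419--438.

\bibitem{mt} B. Mazur and J. Tate, \emph{Canonical height pairings via biextensions}, Arithmetic and Geometry I, Progr. Math. 35, Birkh\"auser, 1983, 195--237.

\bibitem{mo} P. Monsky, \emph{On $p$-adic power series}, Math. Ann. 255 (1981), 217--227.

\bibitem{nsw} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem{ph} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383.

\bibitem{ri} K. Ribet, \emph{Torsion points of abelian varieties in cyclotomic extensions}, Enseign. Math. 27 (1981), 315--319.

\bibitem{ro} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984), 409--423.

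\bibitem{sc} E. Schaefer, \emph{Computing a Selmer group of a Jacobian using functions on the curve}, Math. Ann. 310 (1998), 447--471.

\bibitem{se} J.-P. Serre, \emph{Quelques propri\'et\'es des groupes alg\'ebriques commutatifs}, Appendix II in M. Waldschmidt, Nombres transcendants et groupes alg\'ebriques, Ast\'erisque 69--70 (1979).

\bibitem{va} V. Vatsal, \emph{Special values of anticyclotomic $L$-functions}, Duke Math. J. 116 (2003), 219--261.

\bibitem{w81} M. Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables}, Invent. Math. 63 (1981), 97--127.

\bibitem{w83} M. Waldschmidt, \emph{Sous-groupes analytiques de groupes alg\'ebriques}, Ann. of Math. 117 (1983), 627--657.

\bibitem{wu} C. Wuthrich, \emph{Iwasawa theory of the fine Selmer group}, J. Algebraic Geom. 16 (2007), 83--108.

\end{thebibliography}

\end{document}
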